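\documentclass[11pt, reqno, a4paper]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\tow}{\operatorname{tow}}
\newcommand{\asdim}{\operatorname{asdim}}

\title{Hyperfiniteness of Boundary Actions on CAT(0) Cube Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a countable group acts properly on a uniformly locally finite CAT(0) cube complex, then its orbit equivalence relation on the Roller boundary is hyperfinite. This applies to every proper cocompact action, with no assumption of hyperbolicity, specialness or product structure. The proof is a marker construction in median graphs: markers are computed by a local algorithm in a region lying far ahead of a given vertex, and a ball of any prescribed radius gives rise to boundedly many of them. The construction yields finite Borel asymptotic dimension for the boundary action and for all topologically amenable actions of these groups, free or not. It also shows that a Borel median graph of bounded degree has finite Borel asymptotic dimension exactly when it is uniformly amenable.
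\end{abstract}

\maketitle

%-----------------------
\section{Introduction}

A countable Borel equivalence relation is hyperfinite if it is an increasing union of Borel equivalence relations with finite classes. By the theorem of Connes--Feldman--Weiss \cite{CFW}, an amenable relation becomes hyperfinite once a null set is discarded. Whether anything needs to be discarded is one of the main open problems of the subject (see \cite{JKL}), and the positive results so far depend on the geometry of the orbits.

Actions of groups on their boundaries are a basic source of amenable relations. Hyperfiniteness is known, among other cases, for the action on the Gromov boundary of
\begin{itemize}
\item a free group, by Dougherty--Jackson--Kechris \cite{DJK};
\item a cubulated hyperbolic group, by Huang--Sabok--Shinko \cite{HSS};
\item any hyperbolic group, by Marquis--Sabok \cite{MS}, with a later proof through Borel asymptotic dimension by Naryshkin--Vaccaro \cite{NVa}.
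\end{itemize}

For a group acting properly and cocompactly on a CAT(0) cube complex $X$, the corresponding space is the Roller boundary $\partial X$. The action on it is amenable, by the work of Brodzki--Campbell--Guentner--Niblo--Wright \cite{BCGNW}. The problem we consider is whether its orbit equivalence relation is always hyperfinite. The closest earlier results are due to Oyakawa, who gave a positive answer for virtually special actions \cite{Oya25} and more recently treated actions on products of trees \cite{Oya26}. In both settings the hyperplanes can be sorted into finitely many types, invariantly under a subgroup of finite index, so that hyperplanes of one type do not cross. A general action comes with no such sorting, and a cubulated group may have no proper subgroup of finite index \cite{BM}. To our knowledge the general case has remained open. We settle it here.

\begin{theorem}\label{thm:roller}
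Let $G$ be a countable group acting with finite vertex stabilizers on a uniformly locally finite CAT(0) cube complex $X$. Then the orbit equivalence relation of $G$ on the Roller boundary $\partial X$ is hyperfinite. In particular, this holds for every proper cocompact action on a CAT(0) cube complex.
\end{theorem}

Our method comes from the work of Gao--Hu--Zou \cite{GHZ} on graphs generated by commuting Borel functions. Such a graph may branch heavily in the backward direction, but on the free part each forward orbit is a copy of $\N^n$. In the bounded-to-one case they obtain forward-independent hitting sets from a local algorithm that reads only forward orbits; they credit this step to Weilacher, and it builds on \cite{Ber,SWY}. From these sets they construct marker regions whose roots lie far ahead of the regions themselves, separate the parallel faces of the regions, and deduce finite Borel asymptotic dimension. Hyperfiniteness for bounded-to-one commuting functions is a theorem of Shinko--Weilacher--Yu \cite{SWY}, and it is the tool applied in \cite{Oya26}. Finite Borel asymptotic dimension without freeness is proved in \cite{Wang,WYZ}.

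In a cube complex, the role of the forward orbit of a vertex $x$ is played by the interval from $x$ to a boundary point $\xi$, which embeds in $\Z^n$ \cite{BCGNW}. There are no commuting functions, however, and the intervals from nearby vertices to $\xi$ need not agree however far ahead one looks. A local algorithm may therefore receive many different inputs from the vertices of one ball. Our main work is to replace the intervals by regions for which the number of inputs is bounded in terms of the dimension alone. We give each halfspace a slowly varying weight and add the weights along nested chains. This pulls apart the values of parallel faces, so that only boundedly many faces are close to the cutoff defining the region.

The construction needs neither local finiteness nor an exactly equivariant boundary point. For an action of $G$ on $X$ and a vertex $o$, put
$$
\gamma(t)=|\{g\in G\colon d(o,go)\le t\}|,
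$$
where $d$ is the combinatorial metric. We say that the action has \emph{moderate growth} if $\gamma(t)$ is finite for all $t$ and
\begin{equation}\label{eq:growth}
\liminf_{t\to\infty}\frac{\log^*\gamma(t)}{\sqrt t}=0 .
\end{equation}
Here $\log^*$ is the iterated logarithm, so \eqref{eq:growth} holds whenever $\gamma$ is bounded by a fixed iterate of the exponential function. For example, $\gamma$ is at most exponential in the setting of Theorem~\ref{thm:roller}, and also when $G$ is finitely generated and its orbit map is a quasi-isometric embedding. We write $\overline X$ for the Roller compactification.

\begin{theorem}\label{thm:actions}
Let a countable group $G$ act with moderate growth on a countable CAT(0) cube complex $X$ of finite dimension $n$. Let $G$ act in a Borel way on a standard Borel space $Y$, and assume one of the following:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.7em]
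\item there is a $G$-equivariant Borel map $Y\to\overline X$;
\item $Y$ is compact metrizable, and the action is continuous and topologically amenable.
\end{enumerate}
Then the action on $Y$ has finite Borel asymptotic dimension, with a bound depending only on $n$. In particular, its orbit equivalence relation is hyperfinite.
\end{theorem}

No freeness is assumed in Theorem~\ref{thm:actions}. We do not know whether \eqref{eq:growth} can be omitted.

The same markers apply when there is no group. A \emph{Borel median graph} is a Borel graph each of whose components is the $1$-skeleton of a CAT(0) cube complex. A Borel graph is \emph{uniformly amenable} if for every $\varepsilon>0$ one can assign to its vertices, in a Borel way, probability measures on their components so that adjacent vertices receive measures at $\ell^1$-distance at most $\varepsilon$.

\begin{theorem}\label{thm:graphs}
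Let $\GG$ be a Borel median graph of bounded degree on a standard Borel space $Y$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.7em]
\item $\GG$ has finite Borel asymptotic dimension if and only if it is uniformly amenable.
\item If a countable amenable group acts on $Y$ in a Borel way and each orbit is contained in a component of $\GG$, then the orbit equivalence relation is hyperfinite.
\end{enumerate}
\end{theorem}

For acyclic graphs, which are the median graphs of dimension one, these statements go back to Naryshkin--Vaccaro \cite{NVb}, who need no degree bound for (ii).

\medskip
\noindent\textbf{Organization.}
Section~2 fixes notation and states the results that we quote on Borel asymptotic dimension and median graphs. In Section~3 we find independent hitting sets in subsets of a median graph that do not branch much. Section~4 constructs the forward regions and proves the marker theorem. The three theorems above are derived in Section~5.

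%-----------------------
\section{Preliminaries}

We write $\N^+$ for the set of positive integers and $B(x,t)$ for a closed ball. Let $\tow(1)=2$ and $\tow(\ell+1)=2^{\tow(\ell)}$, and let $\log^*t$ be the least $\ell\in\N^+$ with $t\le\tow(\ell)$.

\subsection{Borel asymptotic dimension}

An \emph{extended metric} $\rho$ on a set $Y$ is a metric that may take the value $\infty$. It is \emph{proper} if all balls of finite radius are finite. We write $E_\rho$ for the equivalence relation $\rho(y,y')<\infty$.

\begin{definition}[\cite{CJMST}]
Let $\rho$ be a Borel extended metric on a standard Borel space $Y$. We write $\asdim_B(Y,\rho)\le k$ if for every $r\in\N^+$ there is a Borel equivalence relation on $Y$ whose classes have uniformly bounded diameter and such that every ball of radius $r$ meets at most $k+1$ classes. If this holds for some $k$, then $(Y,\rho)$ has \emph{finite Borel asymptotic dimension}.
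\end{definition}

For a Borel graph we use its graph metric. For a Borel action of a countable group $G$ we use $\rho(y,y')=\min\{|g|\colon gy=y'\}$, where $|\cdot|$ is a proper length function on $G$. The dimension does not depend on the choice of $|\cdot|$.

\begin{lemma}[{\cite[Section 7]{CJMST}}]\label{lem:hyp}
Let $\rho_1\ge\rho_2\ge\cdots$ be proper Borel extended metrics on a standard Borel space, each of finite Borel asymptotic dimension. Then $\bigcup_k E_{\rho_k}$ is hyperfinite. In particular, each $E_{\rho_k}$ is hyperfinite.
\end{lemma}

\begin{lemma}[{\cite[Proposition 4.6]{KST}}]\label{lem:KST}
A Borel graph of maximum degree at most $\Delta<\infty$ has a proper Borel coloring with $\Delta+1$ colors.
\end{lemma}

\subsection{Median graphs}

The $1$-skeleta of CAT(0) cube complexes are exactly the median graphs \cite{Che,Rol}. We identify a complex with the vertex set $X$ of this graph, write $d$ for the graph metric, and always assume that $X$ is countable. Groups act by graph automorphisms.

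An oriented edge $(u,v)$ determines the \emph{halfspace} $\{w\in X\colon d(w,v)<d(w,u)\}$. Let $\HH$ be the set of halfspaces. The complement $h^*$ of a halfspace $h$ is again a halfspace, and $\{h,h^*\}$ is called a \emph{hyperplane}. Two halfspaces are \emph{nested} if one contains the other. They \emph{cross} if each side of one hyperplane meets each side of the other. Put
$$
\HH(x,y)=\{h\in\HH\colon x\notin h,\ y\in h\}.
$$
We use the following standard facts; see \cite{Sag,Rol}.
\begin{enumerate}[label=(M\arabic*),leftmargin=3.2em]
\item $d(x,y)=|\HH(x,y)|$.
\item The dimension of $X$ is the supremum of the sizes of families of pairwise crossing halfspaces. It is at most the maximum degree.
\item Let $x\in X$, and let $W$ be a finite set of pairwise intersecting halfspaces that omit $x$. Suppose that $k\in W$ whenever $k$ is a halfspace that omits $x$ and contains a member of $W$. Then $W=\HH(x,z)$ for a unique $z\in X$.
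\end{enumerate}
We also note that, for halfspaces $h$ and $k$,
\begin{equation}\label{eq:strict}
h\subsetneq k\ \text{ and }\ x\notin k\quad\Longrightarrow\quad d(x,h)\ge d(x,k)+1 .
\end{equation}
Indeed, a shortest path from $x$ to $h$ enters $h$ along its last edge. By (M1) it cannot enter $k$ along the same edge, so it enters $k$ earlier.

The \emph{Roller compactification} $\overline X$ consists of the sets $\xi\subseteq\HH$ of pairwise intersecting halfspaces that contain one side of each hyperplane. It is a closed subset of $2^{\HH}$. A vertex is identified with the set of halfspaces containing it, and the \emph{Roller boundary} is $\partial X=\overline X\setminus X$.

\subsection{Headings and flags}

The next notion specifies which way is forward.

\begin{definition}
A \emph{heading} on $X$ is a function $\mu\colon\HH\to[0,1]$ such that $\mu(h)+\mu(h^*)=1$ for all $h$, and $\mu(h_1)+\cdots+\mu(h_j)\le1$ whenever $h_1,\dots,h_j$ are pairwise disjoint. We put $\|\mu-\mu'\|=\sup_h|\mu(h)-\mu'(h)|$.

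A \emph{flag} is a pair $p=(x,\mu)$ consisting of a vertex and a heading. Flags $(x,\mu)$ and $(x',\mu')$ are \emph{$(r,\varepsilon)$-close} if $d(x,x')\le r$ and $\|\mu-\mu'\|\le\varepsilon$.
\end{definition}

If $h\subseteq k$, then $h$ and $k^*$ are disjoint, so $\mu(h)\le\mu(k)$. Any two halfspaces on which $\mu$ exceeds $1/2$ intersect.

The headings form a closed subset of $[0,1]^{\HH}$ in the product topology, and an automorphism $g$ acts on them by $(g\mu)(h)=\mu(g^{-1}h)$. The indicator function of a point of $\overline X$ is a heading. A probability measure $\lambda$ on $X$ gives the heading $h\mapsto\lambda(h)$, and the distance between two such headings is at most the $\ell^1$-distance between the measures.

%-----------------------
\section{Independent Hitting Sets}

In this section and the next, $X$ is a median graph of dimension at most $n\in\N^+$, and
$$
m=\binom{n+3}{3}.
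$$

\begin{definition}
A set $K\subseteq X$ is \emph{narrow} if there are no four pairwise disjoint halfspaces that all meet $K$.
\end{definition}

The following is our counterpart of \cite[Theorem 3.1]{GHZ}. The coloring in it is an arbitrary function, and independence is required only between vertices of different colors. This is what will allow us to treat actions that are not free.

\begin{theorem}\label{thm:hitting}
For all $n,R\in\N^+$ there is $C_0\in\N^+$ with the following property. Let $\ell\in\N^+$. To every narrow set $K\subseteq X$ and every $c\colon X\to\{1,\dots,\tow(\ell)\}$ one can assign a set $H(K,c)\subseteq K$ so that:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.7em]
\item every vertex of $K$ is within distance $R$ of $H(K,c)$;
\item vertices of $H(K,c)$ at distance at most $R$ have the same color;
\item $c$ takes at most $9^m$ values on any subset of $H(K,c)$ of diameter at most $4R$;
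\item for $w\in K$, whether $w\in H(K,c)$ depends only on the isomorphism type of the colored metric space $K\cap B(w,C_0\ell)$ with base point $w$.
\end{enumerate}
\end{theorem}

We prepare for the proof with three lemmas. The first two show that narrow sets have the packing properties of $\Z^m$. The use of Dilworth's theorem for this purpose appears in \cite{BCGNW}, and its combination with Ramsey's theorem in \cite{Hag}.

\begin{lemma}\label{lem:antichain}
Let $\mathcal A$ be a family of halfspaces that all omit a common vertex. If no two members of $\mathcal A$ are nested and no four are pairwise disjoint, then $|\mathcal A|<m$.
\end{lemma}

\begin{proof}
Any two members of $\mathcal A$ are disjoint or cross. By the Erd\H{o}s--Szekeres bound for Ramsey numbers, among $m$ members there would be four that are pairwise disjoint or $n+1$ that pairwise cross. The latter is impossible by (M2).
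\end{proof}

\begin{lemma}\label{lem:packing}
Let $K$ be narrow and $F\subseteq K$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.7em]
\item If $F$ has diameter at most $t\in\N$, then $|F|\le(t+1)^m$.
\item If $F$ has diameter at most $4R$ and its distinct points are more than $R$ apart, then $|F|\le9^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $F$ is finite and nonempty. Fix $v\in F$, and let $\mathcal B$ be the set of halfspaces that meet $F$ and omit $v$. It is finite by (M1). By Lemma~\ref{lem:antichain} and Dilworth's theorem, $\mathcal B$ is a disjoint union of chains $\mathcal B_1,\dots,\mathcal B_m$ under inclusion, some possibly empty.

For $w\in F$, let $f_i(w)$ be the number of members of $\mathcal B_i$ containing $w$. These members form a final segment of the chain. Hence $|f_i(w)-f_i(w')|$ counts the members of $\mathcal B_i$ that contain exactly one of $w,w'$. Every hyperplane separating two points of $F$ has exactly one side in $\mathcal B$. By (M1), the map $(f_1,\dots,f_m)$ embeds $F$ isometrically in $\Z^m$ with the $\ell^1$-metric.

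This gives (i). For (ii), the open $\ell^1$-balls of radius $R/2$ in $\mathbb R^m$ around the images of the points are disjoint and lie in one ball of radius $9R/2$. Comparing volumes gives the bound.
\end{proof}

The third lemma is the classical local algorithm for maximal independent sets.

\begin{lemma}[{\cite{CV,Lin}}]\label{lem:linial}
For every $\Delta$ there is $C_1\in\N^+$ such that, for every $\ell\in\N^+$, there is a rule with the following properties. Given a graph of maximum degree at most $\Delta$ and a proper coloring of it with values in $\{1,\dots,\tow(\ell)\}$, the rule selects a maximal independent set. Whether a vertex is selected depends only on the isomorphism type of the rooted colored ball of radius $C_1\ell$ around it.
\end{lemma}

This is often stated for distinct identifiers, but the algorithm uses only that they form a proper coloring. One round of Linial's reduction replaces $q$ colors by $O(\Delta^2\log q)$ colors. After $O(\ell)$ rounds the number of colors is bounded in terms of $\Delta$, and the color classes are then processed greedily.

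\begin{proof}[Proof of Theorem~\ref{thm:hitting}]
Form a graph on $K$ by joining $w$ and $w'$ when $d(w,w')\le R$ and $c(w)\ne c(w')$. By definition $c$ is a proper coloring of this graph, and by Lemma~\ref{lem:packing}(i) the degrees are at most $\Delta=(2R+1)^m$. Let $H(K,c)$ be the maximal independent set given by Lemma~\ref{lem:linial}, and put $C_0=RC_1$. Maximality gives (i), independence gives (ii), and locality gives (iv).

For (iii), choose in the given subset a maximal set of points that are pairwise more than $R$ apart. It has at most $9^m$ points by Lemma~\ref{lem:packing}(ii). By (ii), every other point of the subset has the color of one of them.
\end{proof}

%-----------------------
\section{Structural Theorems}

We now attach to each flag a finite \emph{window} $V(p)$ and a set of \emph{markers} inside it. The essential feature of the next theorem is that $N$ does not depend on $r$.

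\begin{theorem}\label{thm:markers}
Let $n,r\in\N^+$, and put $R=r+2n(r+1)$ and $N=18^m$. There is $C\in\N^+$ such that for every $\ell\in\N^+$ there is $\varepsilon>0$ with the following property.

In every median graph $X$ of dimension at most $n$, one can assign to each flag $p=(x,\mu)$ a set $V(p)\subseteq X$, and to each flag $p$ and each $c\colon X\to\{1,\dots,\tow(\ell)\}$ a nonempty set $M(p,c)\subseteq V(p)$, so that:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.7em]
\item $V(p)$ is contained in $B(x,C\ell^2)$, has diameter at most $6R$, and has at most $(6R+1)^m$ elements;
\item if $\mathcal P$ is a set of flags that are all $(r,\varepsilon)$-close to one flag $p$, then $\bigcup_{p'\in\mathcal P}M(p',c)$ is covered by at most $N$ sets, each of which is monochromatic and is contained in $V(p')$ for some $p'\in\mathcal P$;
\item both assignments commute with isomorphisms of median graphs.
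\end{enumerate}
\end{theorem}

The proof is given in Subsection~\ref{ss:markers}. Until then we fix $r$ and $R$ as in the theorem, together with an integer $L\in\N^+$ to be specified later. We call two flags \emph{close} if they are $(r,\frac1{2L})$-close.

\subsection{Forward centers}

For a flag $p=(x,\mu)$ and a halfspace $h$, define the \emph{weight}
$$
\omega_p(h)=\max\bigl\{0,\ L\,(2\mu(h)-1)-d(x,h)\bigr\}.
$$
Thus $h$ has positive weight when the heading favors it strongly enough in comparison with its distance from $x$. This is a quantitative form of the familiar device of orienting each hyperplane toward the side of larger measure; see \cite{CFI}, and \cite{NVb} for trees.

We have $0\le\omega_p\le L$, and $\omega_p(h)\le\omega_p(k)$ when $h\subseteq k$. If $p$ and $p'$ are close, then
\begin{equation}\label{eq:slow}
|\omega_p(h)-\omega_{p'}(h)|\le r+1\qquad\text{for all }h\in\HH .
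\end{equation}

\begin{lemma}\label{lem:four}
For any flag $p$ and any four pairwise disjoint halfspaces, one of the four, say $k$, satisfies $\omega_p(k^*)\ge L/3$.
\end{lemma}

\begin{proof}
Let $p=(x,\mu)$. At least three of the halfspaces omit $x$, and one of these, $k$, has $\mu(k)\le1/3$. Then $d(x,k^*)=0$ and $2\mu(k^*)-1\ge1/3$.
\end{proof}

\begin{lemma}\label{lem:center}
For each flag $p=(x,\mu)$ there is a unique vertex $z_p$ such that $\HH(x,z_p)$ equals
$$
W_p=\{h\in\HH\colon x\notin h,\ \omega_p(h)>0\}.
$$
Moreover:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.7em]
\item $d(x,z_p)\le nL$;
\item $z_p\in h$ whenever $\omega_p(h)>0$;
\item $d(z_p,z_{p'})\le R$ whenever $p$ and $p'$ are close.
\end{enumerate}
\end{lemma}

\begin{proof}
The members of $W_p$ pairwise intersect, since $\mu>1/2$ on them. If $h\subsetneq k$ both belong to $W_p$, then $\omega_p(k)\ge\omega_p(h)+1$ by \eqref{eq:strict}. Hence, for each $j\in\N$, no two members of $W_p$ with weights in $(j,j+1]$ are nested. They intersect and omit $x$, so they cross. By (M2),
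\begin{equation}\label{eq:count}
|\{h\in W_p\colon\omega_p(h)\le t\}|\le nt\qquad\text{for all }t\in\N^+ .
\end{equation}
In particular $|W_p|\le nL$. As $\omega_p$ is monotone, (M3) applies and gives $z_p$, and (i) follows from (M1).

Suppose that $\omega_p(h)>0$. If $x\notin h$, then $h\in W_p$, so $z_p\in h$. If $x\in h$, then $h^*$ omits $x$, and $h^*\notin W_p$ because $\mu(h^*)<1/2$. Therefore $z_p\notin h^*$. This proves (ii).

For (iii), let $p'=(x',\mu')$, and consider the hyperplanes separating $z_p$ from $z_{p'}$. At most $r$ of them separate $x$ from $x'$. Each of the others has a side $h$ omitting both $x$ and $x'$, and this side lies in exactly one of $W_p$ and $W_{p'}$. If $h\in W_p\setminus W_{p'}$, then $\omega_{p'}(h)=0$, so $\omega_p(h)\le r+1$ by \eqref{eq:slow}. By \eqref{eq:count} there are at most $n(r+1)$ such $h$. The same bound holds with $p$ and $p'$ exchanged, and the total is at most $R$.
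\end{proof}

\subsection{Forward regions}

A first attempt at a region around $z_p$ is to intersect the halfspaces whose weight exceeds a fixed cutoff. The difficulty is that a long chain of halfspaces near $z_p$ can have nearly equal weights. If these are near the cutoff, the number of regions arising from flags close to $p$ grows with $r$. We therefore apply the cutoff to a different quantity.

\begin{definition}
The \emph{accumulated weight} of a halfspace $h$ is
$$
\sigma_p(h)=\sup\Bigl\{\sum_{i=1}^j\omega_p(h_i)\colon j\in\N,\ h_1,\dots,h_j\in\HH,\ h\supseteq h_1\supsetneq\cdots\supsetneq h_j\Bigr\}.
$$
The \emph{forward region} of $p$ is
$$
K_p=\bigcap\{h\in\HH\colon\sigma_p(h)\ge L/4\},
$$
where the empty intersection is $X$.
\end{definition}

Terms of weight zero may be dropped from a chain. If $b$ is a vertex outside $h$, the remaining terms lie in $\HH(b,z_p)$ by Lemma~\ref{lem:center}(ii). Consequently,
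\begin{equation}\label{eq:short}
\text{if $b\notin h$, then chains with at most $d(b,z_p)$ terms suffice to compute $\sigma_p(h)$.}
\end{equation}
By monotonicity of $\omega_p$, it follows that
\begin{equation}\label{eq:compare}
\omega_p(h)\le\sigma_p(h)\le d(b,z_p)\,\omega_p(h)\qquad\text{for all }b\notin h.
\end{equation}
Placing $h$ at the head of a chain inside $k$ shows that
\begin{equation}\label{eq:gap}
\sigma_p(h)\ge\sigma_p(k)+\omega_p(h)\qquad\text{whenever }k\subsetneq h .
\end{equation}

\begin{lemma}\label{lem:narrow}
The set $K_p$ is narrow and contains $z_p$.
\end{lemma}

\begin{proof}
Given four pairwise disjoint halfspaces, Lemma~\ref{lem:four} and \eqref{eq:compare} provide one of them, $k$, with $\sigma_p(k^*)\ge L/3$. Then $K_p\subseteq k^*$, so $k$ misses $K_p$. If $\sigma_p(h)\ge L/4$, then $\omega_p(h)>0$ by \eqref{eq:compare}, and so $z_p\in h$ by Lemma~\ref{lem:center}(ii).
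\end{proof}

The next proposition takes the place of the separation of faces in \cite[Section 4]{GHZ}.

\begin{proposition}\label{prop:traces}
Let $S\ge R$ be an integer and let $L=25(r+1)S^2$. For every flag $p$, there are at most $2^m$ distinct sets of the form
$$
K_{p'}\cap B(z_p,S)\qquad\text{with $p'$ close to $p$.}
$$
\end{proposition}

\begin{proof}
Write $B=B(z_p,S)$ and $\eta=2S(r+1)$. The choice of $L$ ensures that
\begin{equation}\label{eq:L}
L/4-\eta>2S\eta\qquad\text{and}\qquad L/4+\eta<L/3 .
\end{equation}
Let $\HH_B$ be the set of halfspaces that do not contain $B$. The set $K_{p'}\cap B$ is determined by which $h\in\HH_B$ satisfy $\sigma_{p'}(h)\ge L/4$.

\begin{claim}\label{clm:slow}
If $p'$ is close to $p$ and $h\in\HH_B$, then $|\sigma_p(h)-\sigma_{p'}(h)|\le\eta$.
\end{claim}

\begin{proof}[Proof of the claim]
Choose $b\in B\setminus h$. By Lemma~\ref{lem:center}(iii), both $z_p$ and $z_{p'}$ are within distance $2S$ of $b$. By \eqref{eq:short}, both suprema can be taken over the chains in $h$ with at most $2S$ terms. On each such chain the two sums differ by at most $2S(r+1)$, by \eqref{eq:slow}.
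\end{proof}

Now let
$$
U=\{h\in\HH_B\colon|\sigma_p(h)-L/4|\le\eta\}.
$$

\begin{claim}\label{clm:few}
$|U|<m$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $h\in U$. Applying \eqref{eq:compare} with $b\in B\setminus h$, and then \eqref{eq:L}, we obtain
$$
\omega_p(h)\ge\frac{L/4-\eta}{S}>2\eta
\qquad\text{and}\qquad
\omega_p(h)\le L/4+\eta<L/3 .
$$
By the first inequality and Lemma~\ref{lem:center}(ii), $h$ contains $z_p$. The values of $\sigma_p$ on $U$ differ by at most $2\eta$, so the first inequality and \eqref{eq:gap} also show that no two members of $U$ are nested. By the second inequality and Lemma~\ref{lem:four}, no four members of $U$ have pairwise disjoint complements. Thus Lemma~\ref{lem:antichain} applies to $\{h^*\colon h\in U\}$, with $z_p$ as the omitted vertex.
\end{proof}

By Claim~\ref{clm:slow}, for $h\in\HH_B\setminus U$ the truth of $\sigma_{p'}(h)\ge L/4$ is the same for all $p'$ close to $p$. Hence $K_{p'}\cap B$ is determined by a subset of $U$, and Claim~\ref{clm:few} finishes the proof.
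\end{proof}

\subsection{Marker sets}\label{ss:markers}

\begin{proof}[Proof of Theorem~\ref{thm:markers}]
Let $C_0$ be given by Theorem~\ref{thm:hitting} for $n$ and $R$, and put
$$
C=25n(r+1)(C_0+2R)^2+3R .
$$
Given $\ell$, let
$$
S=C_0\ell+2R,\qquad L=25(r+1)S^2,\qquad\varepsilon=\frac1{2L}.
$$
With this value of $L$, define
$$
V(p)=K_p\cap B(z_p,3R),\qquad M(p,c)=H(K_p,c)\cap B(z_p,R).
$$
By Lemma~\ref{lem:narrow} and Theorem~\ref{thm:hitting}(i), the set $M(p,c)$ is defined and nonempty. Since $nL+3R\le C\ell^2$, part (i) follows from Lemmas~\ref{lem:center}(i) and~\ref{lem:packing}(i). Part (iii) holds because $z_p$ and $K_p$ were defined without any choices, and $H$ satisfies Theorem~\ref{thm:hitting}(iv).

For (ii), divide $\mathcal P$ into classes according to the set $K_{p'}\cap B(z_p,S)$. By Proposition~\ref{prop:traces} there are at most $2^m$ classes. If $w\in B(z_p,2R)$, then $B(w,C_0\ell)\subseteq B(z_p,S)$. By Theorem~\ref{thm:hitting}(iv), the set
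$$
F=H(K_{p'},c)\cap B(z_p,2R)
$$
is therefore the same for all $p'$ in one class. For each such $p'$ we have $d(z_p,z_{p'})\le R$, and hence
$$
M(p',c)\subseteq F\subseteq V(p').
$$
By Theorem~\ref{thm:hitting}(iii), $F$ is a union of at most $9^m$ monochromatic sets. Taking these sets for all classes gives a cover by at most $2^m9^m=N$ sets.
\end{proof}

\begin{remark}\label{rem:borel}
The construction is Borel in its data. Halfspaces are coded by oriented edges, and the definitions of $\omega_p$, $z_p$, $\sigma_p$ and $K_p$ use only quantifiers and suprema over finite tuples of vertices. Membership in $H(K_p,c)$ is a fixed function of a finite colored metric space. Thus the conditions $w\in V(p)$ and $w\in M(p,c)$ are Borel when $p$ and $c$ depend in a Borel way on a parameter. By the Luzin--Novikov theorem, the same holds when $X$ ranges over the components of a locally countable Borel median graph.
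\end{remark}

%-----------------------
\section{Applications}

\subsection{Borel asymptotic dimension of group actions}

The two cases of Theorem~\ref{thm:actions} follow from one statement.

\begin{theorem}\label{thm:general}
Let a countable group $G$ act with moderate growth on a median graph $X$ of dimension at most $n$, and in a Borel way on a standard Borel space $Y$. Suppose that for every finite $A\subseteq G$ and every $\varepsilon>0$ there is a Borel map $y\mapsto\mu_y$ from $Y$ to the headings on $X$ such that
\begin{equation}\label{eq:equiv}
\|\mu_{gy}-g\mu_y\|\le\varepsilon\qquad\text{for all }g\in A,\ y\in Y.
\end{equation}
Then the action on $Y$ has Borel asymptotic dimension less than $N=18^m$, where $m=\binom{n+3}{3}$, and its orbit equivalence relation is hyperfinite.
\end{theorem}

\begin{proof}
We use the proper length function given by $|g|=1+d(o,go)$ for $g\ne1$, and the associated proper extended metric $\rho$ on $Y$.

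Since $\gamma$ is finite, every vertex stabilizer $G_w$ is finite. The quotient $Q=(X\times Y)/G$ by the diagonal action is the disjoint union of the spaces $Y/G_w$, where $w$ runs over representatives of the orbits in $X$. Hence $Q$ is a standard Borel space, and the quotient map $(w,y)\mapsto[w,y]$ is Borel and countable-to-one.

Fix $r\in\N^+$, and let $A=\{g\colon d(o,go)\le r\}$. The $\rho$-ball of radius $r$ around $y$ is contained in $Ay$. We will define a Borel map $u\colon Y\to Q$ that has uniformly bounded fibers and takes at most $N$ values on each set $Ay$. Its fibers are the required marker regions.

\medskip
\noindent\textbf{Step 1. The parameters.}
Let $R$ and $C$ be as in Theorem~\ref{thm:markers}, and put $a=(6R+1)^m$. Take $t\to\infty$ along a sequence realizing the limit in \eqref{eq:growth}, and let $\ell=\lfloor\sqrt{t/(2C)}\rfloor$. This gives arbitrarily large $\ell$ with $\log^*\gamma(2C\ell^2)\le\ell-1$. For large $\ell$ we have $a\tow(\ell-1)<\tow(\ell)$. We may thus fix $\ell$ such that, with $D=C\ell^2$,
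\begin{equation}\label{eq:colors}
a\,\gamma(2D)<\tow(\ell).
\end{equation}
Let $\varepsilon$, $V$ and $M$ be given by Theorem~\ref{thm:markers} for this $\ell$. Choose $y\mapsto\mu_y$ satisfying \eqref{eq:equiv}, and put $p(y)=(o,\mu_y)$.

\medskip
\noindent\textbf{Step 2. The coloring.}
For $y\in Y$, let
$$
P(y)=\{[w,y]\colon w\in V(p(y))\}\subseteq Q .
$$
Each $P(y)$ has at most $a$ elements. Join two distinct points of $Q$ if they lie in a common set $P(y)$. This graph is Borel, by Remark~\ref{rem:borel} and the Luzin--Novikov theorem.

To bound its degree, fix $(w,y)$. If $[w,y]\in P(y')$, then $y'=gy$ for some $g$ with $d(o,gw)\le D$. Any two such elements $g,g'$ satisfy
$$
d(o,gg'^{-1}o)=d(g^{-1}o,g'^{-1}o)\le2D .
$$
So there are at most $\gamma(2D)$ possible $y'$, and the degree is at most $a\gamma(2D)$. By \eqref{eq:colors} and Lemma~\ref{lem:KST}, there is a Borel map $\chi\colon Q\to\{1,\dots,\tow(\ell)\}$ that is injective on each $P(y)$. Define a coloring $c_y$ of $X$ by $c_y(w)=\chi([w,y])$. It satisfies $c_{gy}(gw)=c_y(w)$.

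\medskip
\noindent\textbf{Step 3. The marker regions.}
Fix an enumeration of $X$. Let $w(y)$ be the first vertex of $M(p(y),c_y)$, and put
$$
u(y)=[w(y),y].
$$
The map $u$ is Borel by Remark~\ref{rem:borel}. If $u(y)=u(y')$, then $gy=y'$ and $gw(y)=w(y')$ for some $g$. Both $w(y)$ and $w(y')$ lie in $B(o,D)$, so $d(o,go)\le2D$. The fibers of $u$ therefore have $\rho$-diameter at most $2D+1$.

Now fix $y$. For $g\in A$, consider the flag
$$
p_g=g^{-1}p(gy)=(g^{-1}o,\ g^{-1}\mu_{gy}).
$$
By \eqref{eq:equiv} it is $(r,\varepsilon)$-close to $p(y)$. By Theorem~\ref{thm:markers}(iii),
$$
u(gy)=[g^{-1}w(gy),\,y]\qquad\text{and}\qquad g^{-1}w(gy)\in M(p_g,c_y).
$$
By Theorem~\ref{thm:markers}(ii), the union of the sets $M(p_g,c_y)$ for $g\in A$ is covered by at most $N$ sets $F$, each monochromatic for $c_y$ and contained in $V(p_g)=g^{-1}V(p(gy))$ for some $g\in A$. The image of such an $F$ under $w\mapsto[w,y]$ is a subset of $P(gy)$ on which $\chi$ is constant, so it has at most one point. Hence $u$ takes at most $N$ values on $Ay$.

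This proves $\asdim_B(Y,\rho)\le N-1$. The orbit equivalence relation is $E_\rho$, and it is hyperfinite by Lemma~\ref{lem:hyp}.
\end{proof}

\subsection{Boundary actions and amenable actions}

\begin{proof}[Proof of Theorem~\ref{thm:actions}]
We verify \eqref{eq:equiv}. In case (a), let $\mu_y$ be the indicator function of the image of $y$ in $\overline X$. Then $\mu_{gy}=g\mu_y$ for all $g$ and $y$.

In case (b), topological amenability means that for every finite $A\subseteq G$ and $\varepsilon>0$ there is a continuous map $y\mapsto\lambda_y$ into the probability measures on $G$ with $\|\lambda_{gy}-g\lambda_y\|_1\le\varepsilon$ for all $g\in A$ and $y\in Y$. Let $\mu_y$ be the heading given by the image of $\lambda_y$ under $g\mapsto go$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:roller}]
Let $\Delta$ bound the degrees in $X$. Then $X$ is countable, has dimension at most $\Delta$, and $\gamma(t)\le|G_o|(\Delta+1)^t$. So the action has moderate growth. Apply Theorem~\ref{thm:actions}(a) to the inclusion of $Y=\partial X$ in $\overline X$.
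\end{proof}

\subsection{Borel median graphs}

A family $(\lambda_y)_{y\in Y}$ of countably supported probability measures on $Y$ is \emph{Borel} if $(y,v)\mapsto\lambda_y(v)$ is a Borel function. We first treat graphs whose edges are short in a given median graph.

\begin{proposition}\label{prop:subgraph}
Let $\GG$ be a Borel median graph of bounded degree on $Y$, with graph metric $d$. Let $k\in\N^+$, and let $\GG'$ be a uniformly amenable Borel graph on $Y$ whose edges join points at $d$-distance at most $k$. Then $\GG'$ has finite Borel asymptotic dimension.
\end{proposition}

\begin{proof}
Let $n\in\N^+$ bound the degrees of $\GG$, and hence the dimensions of its components. Let $\rho$ be the graph metric of $\GG'$. Fix $s\in\N^+$, and apply Theorem~\ref{thm:markers} with $r=ks$. By Lemma~\ref{lem:KST}, for some $\ell$ there is a Borel map $c\colon Y\to\{1,\dots,\tow(\ell)\}$ that gives different colors to distinct points at $d$-distance at most $6R$. Thus $c$ is injective on every window. Let $\varepsilon$ correspond to this $\ell$.

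Choose a Borel family of measures $\lambda_y$ witnessing uniform amenability of $\GG'$ with constant $\varepsilon/s$. Each $\lambda_y$ gives a heading $\mu_y$ on the $\GG$-component of $y$. Let $u(y)$ be the vertex of least color in $M((y,\mu_y),c)$. The map $u$ is Borel by Remark~\ref{rem:borel}. If $\rho(y,y')\le s$, then $(y,\mu_y)$ and $(y',\mu_{y'})$ are $(r,\varepsilon)$-close. By Theorem~\ref{thm:markers}(ii), $u$ takes at most $N$ values on each $\rho$-ball of radius $s$.

Since $d(y,u(y))\le C\ell^2$, every fiber of $u$ has at most $b=(n+1)^{C\ell^2}$ points. Call two points equivalent if they are joined by a sequence inside one fiber whose consecutive terms are at $\rho$-distance at most $2s$. This is a Borel equivalence relation, and its classes have $\rho$-diameter at most $2sb$. Two points of a $\rho$-ball of radius $s$ with the same value of $u$ are equivalent, so the ball meets at most $N$ classes.
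\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
(i) If $\GG$ is uniformly amenable, apply Proposition~\ref{prop:subgraph} with $\GG'=\GG$.

The converse is the usual averaging argument. Suppose that $\GG$ has Borel asymptotic dimension less than $k$, and fix $s\in\N^+$. Take a Borel equivalence relation witnessing this for radius $s+1$. Its classes are finite, so it has a Borel selector $u$. Let $A_j(y)=u(B(y,j))$, and let $\lambda_y$ be the average of the uniform measures on $A_1(y),\dots,A_s(y)$. If $y$ and $y'$ are adjacent, then
$$
A_{j-1}(y)\subseteq A_j(y')\subseteq A_{j+1}(y).
$$
The sets $A_0(y)\subseteq\cdots\subseteq A_{s+1}(y)$ have at most $k$ elements. Hence $A_j(y')=A_j(y)$ for all but at most $2k$ values of $j\le s$, and $\|\lambda_y-\lambda_{y'}\|_1\le4k/s$.

(ii) Let $\Lambda$ be the amenable group, and write it as an increasing union of finite symmetric sets $A_k$. Let $\GG_k$ join distinct points $y,y'$ when $y'\in A_ky$ and $d(y,y')\le k$. These graphs have bounded degree and increase with $k$. Since orbits lie in components of $\GG$, the union of their connectedness relations is the orbit equivalence relation.

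Given $k$ and $\varepsilon>0$, choose a nonempty finite $\Phi\subseteq\Lambda$ with $|\Phi g\mathbin{\triangle}\Phi|\le\varepsilon|\Phi|$ for all $g\in A_k$. Let $\lambda_y$ be the image of the uniform measure on $\Phi$ under $f\mapsto fy$. Then $\|\lambda_y-\lambda_{y'}\|_1\le\varepsilon$ along the edges of $\GG_k$. These measures need not be supported on components of $\GG_k$. They are supported on components of $\GG$, and this is the only property of the supports used in the proof of Proposition~\ref{prop:subgraph}. Thus each $\GG_k$ has finite Borel asymptotic dimension, and Lemma~\ref{lem:hyp} completes the proof.
\end{proof}

\end{document}
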